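\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand\C{\mathbb C}\newcommand\Q{\mathbb Q}\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}\newcommand\cO{\mathcal O}\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}\newcommand\bM{\mathbf M}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\dv}{div}

\title{Boundedness of flexible Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

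\begin{document}

\begin{abstract}
Irreducible Calabi--Yau varieties of a given dimension are shown to be birationally bounded if they have a fibration which is not of maximal variation, or whose general fiber is not covered by a single Calabi--Yau or symplectic Beauville--Bogomolov factor. Neither the deformation class nor the degree of the fibers is assumed to be bounded. The method also reaches fibrations of maximal variation. For example, it bounds the Calabi--Yau manifolds $X$ with a fibration $X\to Y$ whose general fiber $F$ has at most $h$ moduli and satisfies $h^1(T_F)<h^1(T_X)+\dim Y$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

From dimension three on, it is unknown whether Calabi--Yau varieties form finitely many families. A natural first case is that of varieties with a \emph{fibration}: a projective surjection $f\colon X\to Y$ of normal varieties with connected fibers and $0<\dim Y<\dim X$.

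\begin{question}\label{q}
Are fibered irreducible Calabi--Yau varieties of fixed dimension birationally bounded?
\end{question}

Engel, Filipazzi, Greer, Mauri and Svaldi \cite[Thm.~A]{EFGMS} proved this when the fibers are abelian varieties, or primitive symplectic varieties of a fixed deformation class. Their proof rests on the moduli theory of those fibers. For Calabi--Yau fibers there is an obstacle from the start, since the fibers themselves are not known to be bounded. We show that a bound on the fibers can often be deduced instead of assumed.

Let $F$ be a projective variety over a function field $k$. Its \emph{variation} $\var(F)$ is the least transcendence degree over $\C$ of an algebraically closed subfield of $\bar k$ over which $F_{\bar k}$ is defined. A family has \emph{maximal variation} if the variation of its generic fiber is the dimension of its base.

\begin{definition}
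A \emph{family of fibrations} consists of projective morphisms $\cX\to\cY\to S$, with $\cX$ and $\cY$ flat over a smooth connected variety $S$, such that every $\cX_s\to\cY_s$ is a fibration of an irreducible Calabi--Yau variety. Its members are called \emph{$h$-flexible} if $\dim S\le h$, the family $\cX\to S$ has maximal variation, and $\cX\to\cY$ does not.
\end{definition}

Informally, a general pair $(\cX_s,F)$ can be moved without changing $F$.

\begin{maintheorem}\label{thm:A}
Fix $d\ge3$ and $h\ge0$. The irreducible Calabi--Yau varieties of dimension $d$ which have a fibration $f$ with one of the following properties are birationally bounded:
\begin{enumerate}[leftmargin=4em]
\item[{\rm(NV)}] $f$ is not of maximal variation;
\item[{\rm(DF)}] no quasi-\'etale cover of the general fiber is an irreducible Calabi--Yau or irreducible symplectic variety;
\item[{\rm(FL)}] $f$ is $h$-flexible.
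\end{enumerate}
\end{maintheorem}

Case (NV) is the case $h=0$ of (FL). It contains all isotrivial fibrations. Case (DF) contains the fibrations in abelian varieties, in their quasi-\'etale quotients, and in quasi-\'etale quotients of arbitrary nontrivial products. For manifolds, flexibility can be read off from Hodge numbers.

\begin{corollary}\label{cor:hodge}
Fix $d\ge 3$ and $h\ge0$. The smooth irreducible Calabi--Yau varieties $X$ of dimension $d$ with a fibration $X\to Y$ whose general fiber $F$ satisfies
\[
h^1(F,T_F)\le h\qquad\text{and}\qquad h^1(F,T_F)<h^1(X,T_X)+\dim Y
\]
are birationally bounded.
\end{corollary}

For a hypersurface of bidegree $(2,5)$ in $\PP^1\times\PP^4$, the second inequality reads $101<350+1$. If $F$ has at most one modulus, it can fail only for a rigid $X$ fibered over a curve.

We do not settle Question~\ref{q}. What remains is the case where $F$ is covered by a single irreducible variety and $f$ is not flexible. In addition, the bound in (FL) depends on $h$. A bound for $h^1(F,T_F)$ in terms of $\dim F$ would remove $h$ from Corollary~\ref{cor:hodge}. See \cite{Xu} for recent work on Hodge numbers, which we do not use.

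The idea of the proof is to map $\cX$ to the total space $Z\to T$ of the coarse universal family of the fibers. Flexibility means that $\dim Z<\dim\cX$. We show that $K_Z+\delta M$ then fails to be pseudo-effective, where $M$ is the Hodge class and $\delta>0$ is \emph{uniform}. This produces a rationally connected subfamily, which Birkar's methods bound. The uniformity of $\delta$ lets us pass from that bound to a bound on the fibers.

\subsection{Previous work}

\textbf{Special fibers.} Elliptic fibrations are treated in \cite{Gro,BDCS,FHS,FX}. The closest result to ours is \cite[Thm.~A]{EFGMS}, whose abelian case we use. By the proofs of the hyperk\"ahler SYZ conjecture \cite{EM,OAIc}, its hypothesis on the deformation class is automatic for hyperk\"ahler manifolds with $b_2\ge5$.

\textbf{Polarized fibers.} If $X$ has a divisor of bounded positive volume on the fibers, boundedness is due to Jiao \cite{Jiao} and Jiang--Jiao--Zhu \cite{JJZ}; see also \cite{Zhu}. Our task is to produce such a divisor.

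\textbf{Rationally connected varieties.} Koll\'ar and Larsen \cite{KL} showed that lower-dimensional images of an irreducible Calabi--Yau variety are rationally connected. Birkar \cite{Bir23b}, following \cite{BDCS}, bounded rationally connected $\epsilon$-lc Calabi--Yau pairs in codimension one. An image of $X$ need not come with such a pair structure, and the fibrations on such pairs can have unbounded degree, as Halphen pencils show. Section~\ref{sec:main} deals with both points.

We also rely on two recent preprints: the uniform index theorem \cite{OAIa}, and the theorem on fundamental groups in \cite{FGSW}. Both are stated in Section~\ref{sec:pre}.

\subsection{Additional results}

The proof bounds the fibers as well.

\begin{maintheorem}\label{thm:B}
In cases {\rm(NV)} and {\rm(DF)}, suppose that the generic fiber has no abelian factor. Then it carries a big Weil divisor, defined over $\C(Y)$, whose volume is bounded in terms of $d$.
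\end{maintheorem}

We also show that the Beauville--Bogomolov factors of such a fiber can be separated on a quasi-\'etale cover of the total space (Proposition~\ref{prop:sep}).

\subsection{Outline}

Section~\ref{sec:pre} collects the tools and bounds the base. Section~\ref{sec:rc} adapts Birkar's theorem to function fields. Section~\ref{sec:main} contains the main argument. Sections~\ref{sec:prod} and~\ref{sec:ab} treat fibers with several factors and with an abelian factor. Section~\ref{sec:end} assembles the proofs.

\section{Preliminary material}\label{sec:pre}

The ground field is $\C$, and $k$ denotes a finitely generated extension of it. Varieties over $k$ are geometrically integral. Since $\bar k\simeq\C$, geometric results apply to them. A number is \emph{bounded} if it is bounded above in terms of the fixed data. Volumes of Weil divisors are computed with reflexive sheaves, and \emph{big} means of positive volume.

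\subsection{$K$-trivial varieties}

We follow the terminology of \cite{EFGMS}. A normal projective variety is \emph{$K$-trivial} if it is canonical and $K\sim0$. It is \emph{irreducible Calabi--Yau} (ICY) if it has dimension $n\ge3$ and no quasi-\'etale cover has a nonzero reflexive $j$-form with $0<j<n$. It is \emph{irreducible symplectic} if on each such cover the algebra of reflexive forms is generated by a symplectic form. We say \emph{irreducible} to mean either of these. A $\Q$-factorial terminal model of an ICY variety is ICY, because reflexive forms are birational invariants of klt varieties. A \emph{Calabi--Yau pair} is a projective klt pair $(V,\Delta)$ with $K_V+\Delta\sim_\Q0$.

\begin{theorem}[\cite{HP,FGSW}]\label{thm:bb}
A $K$-trivial variety $F$ has a Galois quasi-\'etale cover $A\times W_1\times\dots\times W_\ell$, where $A$ is abelian and each $W_i$ is irreducible with simply connected regular locus.
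\end{theorem}

Here \cite{FGSW} gives that $\pi_1(W_i^{\rm reg})$ is virtually abelian. It is then finite, as all covers have irregularity zero. If $A=0$, we say that $F$ has \emph{no abelian factor}. In that case the cover is universal. Its automorphisms, including the semilinear ones, permute the factors, since the sheaves $T_{W_i}$ are indecomposable and admit no maps between them.

We use the minimal model program \cite{BCHM,HX} freely, together with the following fact \cite[Thm.~4.3]{GL}, \cite[Prop.~2.5]{Lai}.
\begin{itemize}[leftmargin=4em]
\item[(GM)] If a $\Q$-factorial projective klt pair has $\kappa=\kappa_\sigma\ge0$, then an MMP with scaling ends with a good minimal model.
\end{itemize}

\begin{lemma}[{cf.~\cite[Thm.~14]{KL}}]\label{lem:forms}
Let $W$ be irreducible and $\Q$-factorial.
\begin{enumerate}
\item If there is a nonzero map $\cO_W(D)\to\Omega_W^{[j]}$, then $-D$ is pseudo-effective.
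\item A variety rationally dominated by $W$ is either rationally connected, or non-uniruled of dimension $\dim W$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a resolution of $W$, every torsion-free quotient of $\Omega^j$ has pseudo-effective determinant \cite[Thm.~1.2]{CP}. Pushing forward gives (1).

For (2), let $R$ be a smooth model of the maximal rationally connected quotient. Then $K_R$ is pseudo-effective \cite{GHS,BDPP}. Suppose $0<\dim R<\dim W$. A top form on $R$ spans a saturated subsheaf $\cO_W(D)\subset\Omega_W^{[\dim R]}$ with $D$ pseudo-effective. By (1), $D\equiv0$, so $D$ is torsion. A quasi-\'etale cover then has a nonzero decomposable form of intermediate degree, which is impossible.
\end{proof}

\subsection{Canonical bundle formula}\label{sec:cbf}

\begin{theorem}[\cite{OAIa}]\label{thm:index}
For each $n$ there is an integer $I>0$ such that $I(K_\Sigma+\Delta)\sim0$ for every connected projective slc pair $(\Sigma,\Delta)$ of dimension at most $n$ with standard coefficients and $K_\Sigma+\Delta\sim_\Q0$.
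\end{theorem}

The cited statement assumes a finite coefficient set. Global ACC \cite[Thm.~1.5]{HMX14} reduces standard coefficients to that case. We fix $I$ for $n=d+h$.

For a rational $m$-canonical form $\alpha$ and a divisorial valuation $v=c\cdot\ord_E$, put $a_\alpha(v)=c\,(1+\frac1m\ord_E\alpha)$. This number is unchanged if we pull $\alpha$ back to a finite extension and extend $v$.

Let $V$ be a canonical projective variety over $k=\C(T)$ with torsion canonical class. Let $\omega$ generate $H^0(IK_V)$ and let $\theta$ be a rational top form on $T$. For a prime divisor $P$ over $T$, set
\[
a(P)=\min\{a_{\omega\otimes\theta^I}(v)\ :\ v|_k=\ord_P\},\qquad \bM=\sum_P\big(a(P)-a_\theta(\ord_P)\big)P .
\]
Then $\bM$ is the moduli b-divisor of the canonical bundle formula. It is b-nef and abundant, and it is big if the variation is maximal \cite[Thm.~3.3]{Amb}. Up to $\Q$-linear equivalence, it commutes with dominant base change \cite[Prop.~3.1]{Amb} and is unchanged by quasi-\'etale covers of $V$. For $K$-trivial $V$ it is the class of the Hodge line bundle, so it is additive in products.

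The next lemma is a known consequence of the index theorem; compare \cite{OAIb}.

\begin{lemma}\label{lem:den}
If $\dim V\le d+h$, then $a(P)\in\frac1I\Z$ for all $P$. Hence $I\bM$ is Cartier on any smooth model to which $\bM$ descends.
\end{lemma}

\begin{proof}
Cutting by general hyperplanes, we may assume that $T$ is a curve with local coordinate $t$ at $P$, and that $\theta=dt/t$. Take a $\Q$-factorial dlt minimal model $(\mathcal V,\Sigma)$, with $\Sigma$ the reduced central fiber and $K_{\mathcal V}+\Sigma\sim_\Q0$ near $\Sigma$. By Theorem~\ref{thm:index}, $I(K_\Sigma+\mathrm{Diff})$ has a generator.

Make a normalized base change $t=u^N$ with $N$ divisible enough. The new central fiber $\Sigma'$ is reduced and connected, and $K_{\mathcal V'}+\Sigma'$ is the pullback of $K_{\mathcal V}+\Sigma$. So the generator pulls back to a $\mu_N$-invariant generator of $IK_{\Sigma'}$. The residue of $u^{-NIa(P)}\,\omega\otimes\theta^I$ is a second generator. The two are proportional, so the second is invariant too. This says that $Ia(P)\in\Z$.
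\end{proof}

\subsection{Notions of boundedness}

A class of varieties is \emph{birationally bounded}, resp.\ \emph{bounded in codimension one}, if its members are birational, resp.\ isomorphic in codimension one, to fibers of one projective morphism of finite type schemes.

\begin{theorem}\label{thm:known}
In each dimension, and for fixed $v,\epsilon>0$, the following hold.
\begin{enumerate}
\item {\rm\cite[Cor.~1.6]{Bir23a}} $K$-trivial varieties with an ample Weil divisor of volume at most $v$ are bounded.
\item {\rm\cite[Thm.~1.7]{Bir23b}} Rationally connected varieties $Y$ with a generalized $\epsilon$-lc structure $K_Y+B+\bM_Y\sim_\Q0$ are bounded in codimension one.
\item {\rm\cite[Cor.~1.9]{JJZ}} $K$-trivial varieties with a fibration over a rationally connected base, and a $\Q$-Cartier Weil divisor whose volume on the general fiber lies in $(0,v]$, are bounded in codimension one.
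\end{enumerate}
\end{theorem}

An \emph{$r$-model} of a Calabi--Yau pair $(V,\Delta)$ is a birational map from $V$ to a subvariety $V'$ of a projective space with two properties. First, $\deg V'\le r$. Second, the prime divisors on the normalization of $V'$ which are exceptional over $V$, or are components of $\Delta$, have total degree at most $r$. We write $H_V$ for the transform on $V$ of a general hyperplane section. The next lemma uses the standard technique of \cite{HMX13}.

\begin{lemma}\label{lem:model}
Fix $n,r,I$. Let $(V,\Delta)$ be a Calabi--Yau pair of dimension $n$ with $I(K_V+\Delta)\sim0$ and with an $r$-model.
\begin{enumerate}
\item The volume of $H_V$ is bounded, and a bounded multiple of $H_V$ is very ample on its ample model.
\item If $\Delta$ has standard coefficients, there are finitely many possibilities for the orbifold fundamental group of $(V^{\rm reg},\Delta)$.
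\end{enumerate}
\end{lemma}

\begin{proof}
Stratifying Chow varieties and resolving, we obtain a resolution $\hat V\to V'$ and an snc divisor $\Sigma$ on it which contains all components of $\Delta$ and all divisors exceptional over $V$. The pair $(\hat V,\Sigma)$ lies in one of finitely many log smooth families whose strata have irreducible fibers.

The crepant sub-boundary $\hat\Delta=\hat\Delta^+-\hat\Delta^-$ is supported on $\Sigma$. Its coefficients are less than $1$ and lie in $\frac1I\Z$, and $\hat\Delta\equiv-K_{\hat V}$. So they have finitely many possible values, and we fix them. After blowing up strata, the components of $\hat\Delta^+$ are disjoint. Then every divisor of log discrepancy at most $1$ appears on $\hat V$, so $\hat V\dashrightarrow V$ is a birational contraction. Let $E\subset\Sigma$ be its reduced exceptional divisor, which contains the support of $\hat\Delta^-$. We also fix which components of $\Sigma$ belong to $E$.

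The varieties $\hat V\setminus E$ and $V^{\rm reg}$ are isomorphic in codimension one. So (2) follows from the topological local triviality of log smooth families.

Let $\hat H$ be the pullback of a general hyperplane. For integers $t\ge1$ put
\[
G_t=\hat H+t(E+2I\hat\Delta^-)\sim 2It\Big(K_{\hat V}+\hat\Delta^++\tfrac1{2I}E+\tfrac1{2It}\hat H\Big).
\]
The boundary on the right is klt and big. By \cite[Thm.~1.8]{HMX13}, each $h^0(jG_t)$ is the same for all our pairs in one family. For any one pair, the section rings of the $G_t$ increase with $t$, and equal that of $H_V$ for $t\ge t_0$. Hence the same $t_0$ works throughout the family. The section rings of $H_V$ are thus fibers of a single relative log canonical algebra, which is finitely generated \cite{BCHM}. This gives (1).
\end{proof}

\begin{lemma}\label{lem:spec}
Consider flat projective families of $K$-trivial varieties over smooth connected bases. If their very general fibers lie in a birationally bounded class, then so do all their fibers.
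\end{lemma}

\begin{proof}
Let $X$ be a terminal model of a very general fiber. On a bounded smooth model of $X$, the divisors exceptional over $X$ are the components of the canonical divisor. So $X$ has an $r$-model with $r$ bounded. By Lemma~\ref{lem:model}, it has a big Weil divisor of bounded volume.

Now let $X_0$ be any fiber. Restrict the family to a curve through $0$ and a very general point. After a finite base change, a $\Q$-factorial terminalization of the total space $\cX$ has a Weil divisor $N$ which is big, of bounded volume, on the generic fiber. Let $\cX'$ be the relative ample model of $N$. By inversion of adjunction $(\cX,X_0)$ is plt, so no divisor over $X_0$ has been extracted, and $(\cX',X_0')$ is plt. Thus $X_0'$ is a $K$-trivial variety birational to $X_0$. As $\cX'$ is smooth along the smooth locus of $X_0'$, the restriction $N|_{X_0'}$ is an ample Weil divisor. Its volume is bounded, so Theorem~\ref{thm:known}(1) applies.
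\end{proof}

\subsection{Boundedness of the base}

A \emph{rational fibration} $X\dashrightarrow Y$ is a rational map which restricts to a fibration between dense open subsets. If $X$ is $K$-trivial with volume form $\Omega$, then its generic fiber is $K$-trivial, and we normalize $\omega\otimes\theta^I=\Omega^I$. Then $a(P)>0$ for all $P$. On any model of $Y$, the boundary divisor $B=\sum(1-a(P))P$ satisfies $K_Y+B+\bM_Y\sim_\Q0$.

\begin{proposition}\label{prop:base}
Every rational fibration of an ICY variety of dimension $d$ is birational to a fibration $f_1\colon X_1\to Y_1$ with the following properties.
\begin{enumerate}
\item $X_1$ is $\Q$-factorial, terminal and ICY, and $Y_1$ is $\Q$-factorial and rationally connected.
\item Every vertical prime divisor of $X_1$ dominates a prime divisor $P\subset Y_1$, and has multiplicity at most $1/a(P)\le I$ in $f_1^*P$.
\item There is a small morphism from $Y_1$ to a normal variety of bounded degree in a projective space. For a general curve section $C$, the numbers $g(C)$, $B\cdot C$ and $\bM_{Y_1}\cdot C$ are bounded.
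\item A pseudo-effective class $\alpha\not\equiv0$ on $Y_1$ has $\alpha\cdot C>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a $\Q$-factorial terminalization of $X$, apply (GM) to a small multiple of the transform of a very ample divisor on $Y$. After flops we get a fibration $X'\to Y'$. The base is rationally connected by Lemma~\ref{lem:forms}.

The valuation of a vertical prime divisor of $X'$ restricts to $m\cdot\ord_P$ for some divisor $P$ over $Y'$. By the definition of $a(P)$ and Lemma~\ref{lem:den}, we have $1/I\le a(P)\le 1/m$. Only finitely many of these $P$ are exceptional over $Y'$, and we extract exactly those \cite[\S4]{BZ}. The result is a generalized $1/I$-lc pair. By Theorem~\ref{thm:known}(2), it is isomorphic in codimension one to a normal variety $Y_2$ with a very ample $H$ of bounded degree. Let $Y_1$ be a small $\Q$-factorialization of $Y_2$.

Take a resolution of $X'$ mapping to $Y_1$. It has a good minimal model $X_1$ over $Y_1$ by \cite[Thm.~1.1]{HX}. The effective divisor $\dv\Omega$ on $X_1$ is pulled back from a divisor on a birational model of $Y_1$ which is ample over $Y_1$. Over each prime divisor of $Y_1$ there is a divisor of $X'$. The form $\Omega$ does not vanish on it, so it survives on $X_1$. Thus the relatively ample divisor is effective and exceptional, hence zero. So $X_1$ is $K$-trivial and isomorphic to $X'$ in codimension one. This proves (1) and (2).

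The genus of $C$ and the number $-K_{Y_1}\cdot C$ are bounded in terms of $\deg Y_2$. As $B\ge0$ and $\bM_{Y_1}$ is pseudo-effective, (3) follows. A prime divisor of degree $e$ on $Y_2$ lies in a hypersurface of degree $e$ not containing $Y_2$. Hence $(\alpha\cdot C)H-\alpha$ is pseudo-effective whenever $\alpha$ is, which gives (4).
\end{proof}

\begin{corollary}\label{cor:crit}
ICY varieties of dimension $d$ with a rational fibration $X\dashrightarrow Y$, whose generic fiber has a big Weil divisor over $\C(Y)$ of bounded volume, are birationally bounded.
\end{corollary}

\begin{proof}
On the generic fiber of $f_1$, take the transform of the divisor and add a large multiple of the exceptional divisors. The result has the original volume. Apply Theorem~\ref{thm:known}(3) to its closure in $X_1$.
\end{proof}

\section{Rationally connected pairs over function fields}\label{sec:rc}

We need polarizations defined over $k$. A bound over $\bar k$ is not enough, since the sum of the conjugates of a bounded polarization can have large volume. We therefore go through the induction of \cite{BDCS,Bir23b}, keeping track of the ground field.

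\begin{proposition}\label{prop:rc}
Fix $n$ and $\epsilon>0$. Let $(V,\Delta)$ be a geometrically rationally connected $\epsilon$-lc Calabi--Yau pair of dimension $n$ over $k$. Then there are a birational contraction $V\dashrightarrow V'$ and a very ample divisor on $V'$ of bounded degree, both defined over $k$.
\end{proposition}

\begin{proof}
We use induction on $n$, and assume that $V$ is $\Q$-factorial.

Suppose first that $\Delta\ne0$. After a $K_V$-MMP, there is a Mori fiber space $g\colon V\to R$. The generalized pair induced on $R$ is $\epsilon'$-lc for some $\epsilon'=\epsilon'(n,\epsilon)>0$ by \cite[Thm.~1.1]{Bir23b}. Its moduli part is b-nef and abundant \cite{Amb}, so $R$ underlies an $\epsilon'/2$-lc Calabi--Yau pair. By induction there is a birational contraction $R\dashrightarrow R'$ with a very ample $H$ of bounded degree.

Let $H_R$ be the transform of a general member of $|H|$. Apply (GM) to $(V,\Delta+\eta g^*H_R)$ for small $\eta>0$. We get a birational contraction of $V$ which maps to $R'$ and is of Fano type over $R'$. Let $g'\colon V'\to R'$ be its relative anticanonical model.

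The pair $(V',\Delta'+\frac12g'^*H)$ is $\min(\epsilon,\frac12)$-lc, with log canonical class $\frac12g'^*H$. Boundedness of Fano type fibrations \cite[Thm.~1.3]{Bir24} says that $(V',g'^*H)$ is log bounded over $\bar k$. So the morphisms $g'$ form a bounded family, and the Cartier index of $K_{V'}$ is bounded \cite[Lem.~2.24]{Bir19}. Since $-K_{V'}$ is $g'$-ample, Noetherian induction gives bounded integers $m,l$ for which $m(lg'^*H-K_{V'})$ is very ample of bounded degree. This divisor is defined over $k$.

Now suppose that $\Delta=0$. As $V$ is uniruled, it is not canonical. Extract a prime divisor $E$ over $k$ to get a Calabi--Yau pair $(V_1,cE)$ with $c>0$. The index of $K_V$ is bounded by Theorem~\ref{thm:index}, so $1/c$ is bounded. The first case gives a contraction $V_1\dashrightarrow V_1'$ to a variety of bounded degree. There $E\equiv-K_{V_1'}/c$ has bounded degree. So $V_1'$ is an $r$-model of $(V,0)$ over $k$, with $r$ bounded. By Lemma~\ref{lem:model}(1), we can take for $V'$ the ample model of $H_V$.
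\end{proof}

\section{Boundedness of the relative polarization}\label{sec:main}

In this section, $\cX\to\cY\to S$ is a family of fibrations of ICY varieties of dimension $d$. We assume that $\dim S\le h$ and that $\cX\to S$ has maximal variation. The base $S$ may be a point.

Put $k=\C(\cY)$. Assume that the generic fiber $F$ has no abelian factor, and let $\tilde F=\prod W_i$ be the universal quasi-\'etale cover of $F_{\bar k}$. The group
\[
\Gamma=\operatorname{Gal}\big(\bar k(\tilde F)/\C(\cX)\big)
\]
acts semilinearly on $\tilde F$ and permutes the factors.

\begin{theorem}\label{thm:pol}
Let $W$ be a factor preserved by $\Gamma$, and suppose that
\begin{equation}\label{eq:hyp}
\dim W+\var(W)<\dim\cX .
\end{equation}
Then $W$ has a $\Gamma$-invariant big Weil divisor whose volume is bounded in terms of $d$ and $h$.
\end{theorem}

\subsection{The coarse universal family}

An ample line bundle on $F$ induces one on $W$ whose isomorphism class is $\Gamma$-invariant. Let $G$ be the finite group of automorphisms of $W$ preserving this class. Let $(V,\Delta)$ be the quotient $W/G$ with its standard branch divisor. It is a Calabi--Yau pair with $I(K_V+\Delta)\sim0$.

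The group $\Gamma$ normalizes $G$, and its $\bar k$-linear elements act through $G$. So $(V,\Delta)$ descends to $k$, and $k(V)\subset\C(\cX)$.

It descends further. In the Deligne--Mumford stack of polarized $K$-trivial varieties of irregularity zero, $W$ defines a $k$-point of the coarse space. The fiber over this point of the coarse space of the universal family is $V$. Let $T$ be a projective model of the closure of the point. Then $V$ is defined over $\C(T)\subset k$, and $\dim T=\var(W)$. If $Z\to T$ is a model of $V$ over $\C(T)$, we obtain a dominant rational map
\[
\psi\colon\cX\dashrightarrow Z,\qquad p:=\dim Z<\dim\cX,
\]
lying over a map $\rho\colon\cY\dashrightarrow T$.

\begin{proposition}\label{prop:rmodel}
The pair $(V,\Delta)$ has an $r$-model over $k$, with $r$ bounded.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:pol}, assuming Proposition~\ref{prop:rmodel}]
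Since $W^{\rm reg}$ is simply connected, $G$ is the orbifold fundamental group of $(V^{\rm reg},\Delta)$. By Lemma~\ref{lem:model}, both $|G|$ and $\vol(H_V)$ are bounded. The pullback of $H_V$ to $W$ is $\Gamma$-invariant, of volume $|G|\vol(H_V)$.
\end{proof}

If $V$ is geometrically uniruled, then it is rationally connected by Lemma~\ref{lem:forms}. Proposition~\ref{prop:rc} then gives an $r$-model, because $\Delta'\equiv-K_{V'}$ has bounded degree and coefficients at least $\frac12$.

\emph{For the rest of the section, $V$ is not uniruled.} Then $\Delta=0$ and $V$ is canonical, so $W\to V$ is quasi-\'etale. By \S\ref{sec:cbf}, the moduli b-divisor $\bM^T$ of $V$ over $T$ is big. If $\bM$ is the moduli b-divisor of $\cX\to\cY$, additivity shows that
\begin{equation}\label{eq:nef}
\bM-\rho^*\bM^T\ \text{ is b-nef.}
\end{equation}

We choose models as follows. Start with a smooth $T$ to which $\bM^T$ descends, and replace $V$ by a small $\Q$-factorialization. By \cite{HX} (see \cite[\S2.3]{EFGMS}), there is a $\Q$-factorial canonical projective model $g\colon Z\to T$ with generic fiber $V$ and with $K_Z$ semiample over $T$. Replace $T$ by the relative canonical model, and let $M$ be the trace of $\bM^T$. Then $IM$ is Cartier, nef and big. The form $\Xi=\omega\otimes\theta^I$ on $Z$ satisfies
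\[
\dv\Xi=I\,g^*D_T
\]
for a $\Q$-Cartier divisor $D_T$ on $T$.

\subsection{A uniform gap}

Let $\cX'\to\cX$ be a terminalization. Let $\mathcal E\subset\Omega^{[1]}_{\cX'}$ be the saturated subsheaf of rank $p$ spanned by forms pulled back from $Z$. For very general $s\in S$, let $f_1\colon X_1\to Y_1$ be the model of $\cX_s\to\cY_s$ from Proposition~\ref{prop:base}.

The varieties $\cX'_s$ and $X_1$ are isomorphic in codimension one. Choose a common smooth open subset $U$, with complement of codimension at least two, along which $\mathcal E$ is a subbundle. Let $\mathcal D$ be the divisor class on $X_1$ extending $\det\mathcal E|_U$.

\begin{lemma}\label{lem:neg}
The class $-\mathcal D$ is pseudo-effective and not numerically trivial.
\end{lemma}

\begin{proof}
Consider the sequence
\[
0\to T_s^*S\otimes\cO_U\to\Omega^1_{\cX'}|_U\to\Omega^1_U\to0 ,
\]
and let $j$ be the generic rank of $\mathcal E|_U\to\Omega_U^1$. Then $j\ge\dim W>0$. The leading term of $\det\mathcal E$, for the induced filtration of $\Omega^p_{\cX'}|_U$, is a nonzero map
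\[
\lambda\colon\det\mathcal E|_U\to\textstyle\bigwedge^{p-j}T_s^*S\otimes\Omega^j_U .
\]
By Lemma~\ref{lem:forms}(1), $-\mathcal D$ is pseudo-effective.

Suppose that $\mathcal D\equiv0$. Then $\mathcal D$ becomes trivial on a quasi-\'etale cover of $X_1$. Since $X_1$ is ICY, we must have $j=d$, and on the cover $\lambda$ is a nonzero constant tensor times the volume form. Therefore $\mathcal E|_U\to\Omega^1_U$ is surjective, and its kernel is $J\otimes\cO_U$ for a constant subspace $J\subset T_s^*S$. By \eqref{eq:hyp}, $\dim J=p-d<\dim S$.

Choose $0\ne\xi\in T_sS$ annihilating $J$. The composite
\[
\Omega^1_{\cX'}|_U\to\Omega^1_{\cX'}|_U/\mathcal E|_U\simeq(T_s^*S/J)\otimes\cO_U\xrightarrow{\ \xi\ }\cO_U
\]
lifts $\xi$ to a vector field along $U$. By normality, it extends to a map $\Omega^1_{\cX}\to\cO_{\cX_s}$. So the first order deformation of $\cX_s$ in the direction $\xi$ is trivial. As $H^1(\cO_{\cX_s})=0$, it is also trivial as a polarized deformation. But the classifying map of $\cX\to S$ is generically finite, hence unramified at $s$. This is a contradiction.
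\end{proof}

\begin{proposition}\label{prop:gap}
There is a rational $\delta=\delta(d,h)>0$ such that $D_T+\delta M$ is not pseudo-effective. In particular, $\dim T>0$.
\end{proposition}

\begin{proof}
Let $r_0$ be the bound for $\bM_{Y_1}\cdot C$ in Proposition~\ref{prop:base}. Choose $\delta$ with $2\delta r_0<1/(I\cdot I!)$.

Suppose that $D_T+\delta M$ is pseudo-effective. Since $M$ is big, there is $\Theta_T\sim_\Q2\delta M$ with $D_T+\Theta_T\ge0$. (If $T$ is a point, take $\Theta_T=0$.) As $Z$ is canonical, the inequality $\frac1I\dv\Xi+g^*\Theta_T\ge0$ persists on a resolution of $Z$.

Take $s$ very general. Regard $\psi^*\Xi$ as a rational section of $(\det\mathcal E)^{\otimes I}$, and let $ID$ be the divisor of its restriction to $X_1$. Thus $ID$ is integral and $D\sim_\Q\mathcal D$. Let $\Theta$ be the trace on $Y_1$ of the pullback of $\Theta_T$. The map to the resolution of $Z$ is defined in codimension one, and regular forms pull back to regular forms. Since $f_1$ contracts no divisor into codimension two, we get
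\begin{equation}\label{eq:ineq}
D+f_1^*\Theta\ge0 .
\end{equation}
Moreover $\Theta\cdot C\le2\delta r_0$ by \eqref{eq:nef}.

By \eqref{eq:ineq}, the horizontal part of $D$ is effective. Since $-D$ is pseudo-effective, this part is zero. Let $\alpha$ be the largest $\Q$-divisor on $Y_1$ with $f_1^*\alpha\le D$. Its coefficient at $P$ is the minimum, over the components of $f_1^*P$, of the coefficient in $D$ divided by the multiplicity. By Proposition~\ref{prop:base}(2), $I\cdot I!\,\alpha$ is integral. By \eqref{eq:ineq}, $\alpha\ge-\Theta$.

By Lemma~\ref{lem:neg}, the class $-f_1^*\alpha=-D+(D-f_1^*\alpha)$ is pseudo-effective and nonzero. Hence so is $-\alpha$, and $-\alpha\cdot C>0$ by Proposition~\ref{prop:base}(4). The curve $C$ lies in the smooth locus of $Y_1$, so
\[
\frac1{I\cdot I!}\le-\alpha\cdot C\le\Theta\cdot C\le2\delta r_0 .
\]
This contradicts the choice of $\delta$.
\end{proof}

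\subsection{A rationally connected subfamily}

Add a small ample $\Q$-divisor to $\delta M$, and scale the sum up to the pseudo-effective threshold. We get an ample divisor $L$ on $T$ such that $L-\delta M$ is ample and $D_T+L$ is pseudo-effective but not big. By \cite[Thm.~0.2]{Amb}, $D_T$ is the log canonical class of a klt pair. So by \cite{BCHM}, $L$ is rational, and $D_T+L$ has a good minimal model, with ample model $T''$ of dimension less than $\dim T$.

Choose a general $\Delta_Z\sim_\Q g^*L$, so that $(Z,\Delta_Z)$ is $\frac12$-lc. By (GM), it has a good minimal model $Z'\to T''$. The class $K_Z+\Delta_Z$ is represented by an effective divisor which is vertical over $T$. So the MMP is an isomorphism over the generic point of $T$.

Let $(Z_0,\Delta_0)$ be the generic fiber of $Z'\to T''$. It is a $\frac12$-lc Calabi--Yau pair over $k''=\C(T'')$. Let $T_0$ be the generic fiber of a resolution of $T\dashrightarrow T''$, and put $b=\dim T_0>0$. Then $Z_0\dashrightarrow T_0$ is a rational fibration with generic fiber $V$. As $IM$ is Cartier, nef and big on $T_0$,
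\begin{equation}\label{eq:low}
L^b\cdot T_0\ge(\delta/I)^b .
\end{equation}

\begin{lemma}\label{lem:Z0}
The variety $Z_0$ is geometrically rationally connected.
\end{lemma}

\begin{proof}
By \cite[Thm.~1.2]{MW}, over $\overline{k''}$ the pair $(Z_0,\Delta_0)$ has a quasi-\'etale cover $(Q,\Delta_Q)\times R$, with $Q$ rationally connected and $R$ a $K$-trivial variety. The map to $T_0$ is given by a linear system proportional to $\Delta_0$. Hence it contracts the general $\{q\}\times R$. So its geometric generic fiber $V$ has a quasi-\'etale cover of the form $Q'\times R$.

Suppose $\dim R>0$. Then $W$ dominates the non-uniruled variety $R$, so $Q'$ is a point by Lemma~\ref{lem:forms}(2). Thus $W$ is the universal quasi-\'etale cover of $R$, and is defined over $\overline{k''}$. This contradicts $\var(W)=\dim T>\dim T''$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rmodel}]
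Put $n=\dim V$ and $e=n+b=\dim Z_0$, so that $e<d+h$. By Lemma~\ref{lem:Z0} and Proposition~\ref{prop:rc}, there is a birational contraction $Z_0\dashrightarrow Z_1$ over $k''$ with a very ample $H$ such that $H^e$ is bounded.

Let $\tilde Z$ be a resolution of $Z_0$ mapping to $Z_1$ and to $T_0$. We write $H$ and $L$ also for the pullbacks to $\tilde Z$. Let $\tilde V$ be the generic fiber of $\tilde Z\to T_0$. The system $|H|$ maps $\tilde V$ birationally onto a variety $V'$ over $\C(T)$. We check that $V'$ is an $r$-model.

Choose a finite linear projection $Z_1\to\PP^e$. Its ramification divisor shows that $K_{Z_1}+(e+1)H$ is effective. The pushforward of $L$ to $Z_1$ is $\Q$-linearly equivalent to $-K_{Z_1}$. So $(e+1)H-L$ has $\Q$-effective pushforward and is anti-nef over $Z_1$. By the negativity lemma, it is $\Q$-effective on $\tilde Z$. As $H$ and $L$ are nef, \eqref{eq:low} gives
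\[
(\delta/I)^b\deg V'\le H^n\cdot L^b\le(e+1)^bH^e .
\]
Thus $\deg V'$ is bounded.

A divisor on $\tilde V$ which is exceptional over $V$ comes from a divisor on $\tilde Z$ which is exceptional over $Z_0$, hence over $Z_1$. It therefore lies in the ramification divisor of $\tilde Z\to\PP^e$. The restriction of that ramification divisor to $\tilde V$ has degree $(K_{\tilde V}+(e+1)H)\cdot H^{n-1}$. By adjunction, this number is controlled by $\deg V'$ and the geometric genus of a general curve section of $V'$. That genus is bounded in terms of $\deg V'$, which finishes the proof.
\end{proof}

\section{Fibers with several factors}\label{sec:prod}

Let $X\to Y$ be a fibration of a $K$-trivial variety whose generic fiber $F$ has no abelian factor. Define $\tilde F=W_1\times\dots\times W_\ell$ and $\Gamma$ as in Section~\ref{sec:main}, with $S$ a point. Let $\Gamma_j\subset\Gamma$ be the stabilizer of $W_j$, and let $X_j$ be the normalization of $X$ in the fixed field of $\Gamma_j$. The proof below is a valuative form of the Reid--Tai age estimate.

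\begin{proposition}\label{prop:sep}
The cover $X_j\to X$ is quasi-\'etale.
\end{proposition}

\begin{proof}
Choose a finite Galois extension $k'/k$ over which the $W_i$ are defined, such that $K=k'(\tilde F)$ is Galois over $\C(X)$ and its Galois group permutes the subfields $K_i=k'(W_i)$. Let $v$ be a valuation of $K$ extending $\ord_D$, for a prime divisor $D\subset X$. Let $\tau$ generate its inertia group, of order $e$. We must show that $\tau$ preserves each $K_i$. For horizontal $D$ we have $e=1$, so assume that $v$ is nontrivial on $k'$.

Let $\mathcal L\subset\Omega_{K/k'}$ be the $\cO_v$-module spanned by the forms $d\log x$ with $x\in K^*$. It has a basis $(dx_a)$, where the $x_a$ are any units whose residues form a transcendence basis over the residue field $\kappa$ of $v|_{k'}$. We take the $x_a$ to be $\tau$-invariant. Similarly, the forms $d\log x$ with $x\in K_i^*$ span an $\cO_v$-module $\mathcal N_i$, with a basis $(dx_{i,a})$ for suitable units $x_{i,a}\in K_i$. Then $\mathcal N=\bigoplus\mathcal N_i\subset\mathcal L$ is a $\tau$-stable sublattice of full rank. Let $\nu$ be the valuation of the determinant of this inclusion.

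\emph{We claim that $\nu<1$.} Choose $t\in k'$ with $v(t)>0$, and units $y_c\in k'$ whose residues form a transcendence basis of $\kappa$. The volume form of $\tilde F$ is a product of volume forms on the factors. So
\[
\Omega=u_0u_1\cdots u_\ell\cdot\frac{dt}t\wedge\bigwedge_c dy_c\wedge\bigwedge_{i,a}dx_{i,a},\qquad u_0\in k',\ u_i\in K_i .
\]
It follows that $1=a_\Omega(v)=v(u_0\cdots u_\ell)+\nu$.

Now take models of the $K_i$ over the valuation ring of $v|_{k'}$, on which the $v|_{K_i}$ are components of the special fiber. In their normalized fiber product, choose a divisor over the product of these components. It defines a valuation $v'$ of $K$ which agrees with $v$ on every $K_i$, and for which the residues of all the $x_{i,a}$ are algebraically independent over $\kappa$. Hence $v(u_0\cdots u_\ell)=a_\Omega(v')$. This is positive because $X$ is canonical, and the claim follows.

Let $z$ be a uniformizer with $\tau z=\zeta z$, where $\zeta$ is a primitive $e$-th root of unity, so $v(z)=1/e$. By averaging, $\mathcal N$ has a basis of $\tau$-eigenvectors. Write their eigenvalues as $\zeta^{m}$ with $0\le m<e$. Since $\mathcal L$ has an invariant basis, such an eigenvector lies in $z^m\mathcal L$. Therefore $\nu\ge\sum m/e$.

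Suppose that $\tau$ cyclically permutes $c\ge2$ factors, of dimension $w\ge2$. On the corresponding block of $\mathcal N/z\mathcal N$, the multiset of eigenvalues is stable under multiplication by $c$-th roots of unity. It splits into $w$ orbits, each contributing at least $(c-1)/2$ to $\sum m/e$. So $\nu\ge1$, contradicting the claim.
\end{proof}

\begin{corollary}\label{cor:prod}
If $X$ is ICY of dimension $d$ and $\ell\ge2$, then $F$ has a big Weil divisor over $k$ whose volume is bounded in terms of $d$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:sep}, $X_j$ is ICY. The Stein factorization of $X_j\to Y$ is a fibration with the same $\tilde F$ and with group $\Gamma_j$. We have $\dim W_j+\var(W_j)\le\dim W_j+\dim Y<d$. So Theorem~\ref{thm:pol}, with $S$ a point, gives a $\Gamma_j$-invariant big Weil divisor $N_j$ on $W_j$ of bounded volume.

Do this for one $j$ in each $\Gamma$-orbit, and define the other $N_i$ by translation. The divisor $\sum\mathrm{pr}_i^*N_i$ is $\Gamma$-invariant and big, of bounded volume. It descends to $F$, as $\tilde F\to F_{\bar k}$ is quasi-\'etale.
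\end{proof}

\section{Fibers with an abelian factor}\label{sec:ab}

Here we extend to quotients of abelian varieties the argument of \cite[\S4.1]{EFGMS}, which combines Zarhin's trick with Deligne's finiteness of monodromy.

\begin{proposition}\label{prop:ab}
ICY varieties of dimension $d$ with a fibration whose generic fiber $F$ has an abelian factor are birationally bounded.
\end{proposition}

\begin{proof}
\textbf{Step 1: reduction.} Take a cover $A\times W$ of $F_{\bar k}$ as in Theorem~\ref{thm:bb}. The images of the subvarieties $A\times\{w\}$ do not depend on the cover. So they are the fibers of a morphism defined over $k$. Passing to the resulting rational fibration of $X$, we may assume that $F_{\bar k}=A/G$, where $G$ acts freely in codimension one and contains no translations. Put $\Lambda=H_1(A,\Z)\simeq\Z^{2n}$. Then $G\subset\GL(\Lambda)$ has bounded order.

If $\Lambda^G\ne0$, the orbits of $\Aut^0(F)$ define a rational fibration of $X$ in abelian varieties. We then conclude by Proposition~\ref{prop:base} and \cite[Thm.~A]{EFGMS}. So assume $\Lambda^G=0$, and take $X_1\to Y_1$ and $C$ as in Proposition~\ref{prop:base}.

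\textbf{Step 2: an abelian scheme.} Spread $F$ out over an open set $U\subset Y_1^{\rm reg}$ over which the regular loci of the fibers form a fiber bundle. The lattice $\Lambda$ is characteristic in the crystallographic group $\pi_1(F^{\rm reg})$. So the fundamental group of the bundle acts on $\Lambda$, through a group $\Phi\subset\GL(\Lambda)$ in which $G$ is normal. The group $\pi_1(U)$ surjects onto $\Phi/G$. By the Lefschetz theorem, so does $\pi_1(C\cap U)$.

The level $3$ subgroup $\Phi(3)$ is torsion-free, so it embeds in $\Phi/G$, with bounded index. It defines a cover $C'\to C$ of bounded degree. Over an open subset of $C'$, the weight one Hodge structures of the covers $A$ glue to an abelian scheme $\mathcal A$ with monodromy group $\Phi(3)$. Its Hodge degree is $\deg(C'/C)\,\bM_{Y_1}\cdot C$, which is bounded.

By Zarhin's trick \cite[\S3.4]{EFGMS}, $(\mathcal A\times\mathcal A^\vee)^4$ is principally polarized. It gives a morphism $\phi$ of bounded degree from $C'$ to the Baily--Borel compactification of the moduli space of principally polarized abelian $8n$-folds with level $3$ structure. The image is not contained in the boundary. So $\mathcal A$ has boundedly many points of bad reduction.

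\textbf{Step 3: ramification.} Let $P\in C$ lie neither on $B$ nor under a point of bad reduction. We claim that the local monodromy at $P$ is trivial in $\Phi/G$.

Since $a(P)=1$, a component $D$ of the fiber of $X_1$ over $P$ has multiplicity one and attains the minimum defining $a(P)$. After a local base change of some degree $N$, the covers $A$ extend to a smooth family with central fiber $A_0$. An extension $\tilde G$ of $\mu_N$ by $G$ acts on this family, and the quotient is birational to $X_1$ over the germ of $C$.

Upstairs, $A_0$ is the only divisor attaining the minimum. So $A_0$ lies over $D$, with ramification index $N$. Its inertia group has order $N$ and acts trivially on $H_1(A_0,\Z)=\Lambda$. Hence it meets $G$ trivially and maps onto $\mu_N$. The local monodromy in $\Phi/G$ is represented by any lift to $\tilde G$ of a generator of $\mu_N$. This proves the claim.

\textbf{Step 4: finiteness of monodromy.} The coefficients of $B$ lie in $\frac1I\Z$, so $B$ meets $C$ in boundedly many points. Let $\Sigma\subset C$ consist of these, the points under the bad reduction, and one more point. By Step 3, the genus of $C'$ is bounded. So the data $(C'\to C,\Sigma,\phi)$ form a bounded family, and have finitely many topological types. Fix one type.

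The group $\pi=\pi_1(C\setminus\Sigma)$ is free. Hence $\Pi=\pi\times_{\Phi/G}\Phi\simeq G\rtimes\pi$ has finitely many possible types as an extension of $\pi$, and we fix one. Its representation on $\Lambda$ is semisimple, because on a subgroup of finite index it is the monodromy of $\mathcal A$. For $\gamma\in\Pi$, a fixed power of $\gamma$ acts through $\Phi(3)$. The eigenvalues of this power are among those of the fixed local system given by $\phi$. So the trace of each $\gamma$ has finitely many possible values.

By the theorems of Procesi and Jordan--Zassenhaus, as in \cite{Del}, there are finitely many such representations of $\Pi$ over $\Z$. Thus there are finitely many possibilities for $\Phi\subset\GL_{2n}(\Z)$, up to conjugacy.

\textbf{Step 5: the polarization.} The lattice $\Lambda_0=(\bigwedge^2\Lambda^*)^\Phi$ spans the monodromy invariant part of $H^2(F,\Q)$. Since $h^{2,0}$ of a resolution of $X$ vanishes, the global invariant cycle theorem shows that $\Lambda_0$ has type $(1,1)$. It contains an ample class. The ample classes form a union of connected components of the nondegenerate locus in $\Lambda_0\otimes\mathbb R$. There are finitely many components, each containing a lattice point. By Step 4, $\Lambda_0$ therefore contains an ample class of bounded degree.

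Push a divisor in this class forward from $A$. We get an effective ample Weil divisor $N$ on $F_{\bar k}$ of bounded volume, whose numerical class is Galois invariant. Since $\Lambda^G=0$, the numerically trivial Weil divisor classes form the character group of $\pi_1(F^{\rm reg})$, which is killed by $|G|^2$. So the linear system of $|G|^2N$ descends to a Severi--Brauer variety over $k$ of bounded dimension. It has a closed point of bounded degree. The sum of the corresponding divisors is defined over $k$, and Corollary~\ref{cor:crit} applies.
\end{proof}

\section{Proofs of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\ell\ge2$, this is Corollary~\ref{cor:prod}. Otherwise $\tilde F=W$ is irreducible, and we are in case (NV). Then $\var(W)\le\var(F)<\dim Y$, so \eqref{eq:hyp} holds with $S$ a point. The divisor of Theorem~\ref{thm:pol} descends to $F$.
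\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
In case (DF), the generic fiber has an abelian factor or at least two factors. We conclude by Proposition~\ref{prop:ab}, or by Corollaries~\ref{cor:prod} and~\ref{cor:crit}.

Case (NV) is contained in (FL). For (FL), let $\cX\to\cY\to S$ be a family exhibiting flexibility, and let $F$ be the generic fiber of $\cX\to\cY$. By Lemma~\ref{lem:spec}, it suffices to bound $\cX_s$ for very general $s$. If $F$ has an abelian factor or several factors, then $\cX_s\to\cY_s$ satisfies (DF). Otherwise $\tilde F=W$ is irreducible, and $\var(W)\le\var(F)<\dim\cY$ gives \eqref{eq:hyp}. The divisor of Theorem~\ref{thm:pol} descends to $F$. It restricts to a big Weil divisor of bounded volume on the generic fiber of $\cX_s\to\cY_s$. Corollary~\ref{cor:crit} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hodge}]
If $h^1(\cO_F)>0$, then (DF) holds. So assume $h^1(\cO_F)=0$. The sheaf $R^1f_*\cO_X=R^1f_*\omega_X$ is torsion-free \cite{Kol}, hence zero. Thus the pullback $L$ of a sufficiently ample line bundle on $Y$ has $H^1(X,L^j)=0$ for all $j\ge1$.

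Put $m=\max\{0,\,h^1(T_F)-\dim Y+1\}$. The hypotheses give $m\le h$ and $m\le h^1(T_X)$. Deformations of $X$ are unobstructed, and $H^2(\cO_X)=0$. So $X$ lies in a smooth projective family $\cX\to S$ with $\dim S=m$ and injective Kodaira--Spencer map, to which $L$ extends. Its fibers are ICY, since Hodge numbers of \'etale covers are deformation invariant.

All sections of the powers of $L$ extend. After shrinking $S$, they define a family of fibrations $\cX\to\cY\to S$ containing $f$. The variation of $\cX\to\cY$ is at most $h^1(T_F)<m+\dim Y=\dim\cY$. So $f$ is $h$-flexible, and Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
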